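\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\fS}{\mathfrak S}
\newcommand{\sU}{\mathsf U}
\newcommand{\sV}{\mathsf V}

\title{\bf On critical elliptic equations and systems\\ in domains with nontrivial integral homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that the critical biharmonic equation with Navier boundary conditions has a positive solution in every bounded Lipschitz domain with nonzero reduced integral homology. This was known for smooth domains with nonzero reduced $\Z_2$-homology. We obtain the same conclusion for the Lane--Emden system of any order $2m<n$, at every point of the critical hyperbola. In particular, these problems are solvable in every simply connected domain of this class which is not contractible.

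\medskip\noindent
Mathematics Subject Classification: 35J40, 35J47, 35B33, 58E05.
\end{abstract}

\section{Introduction}

Let $\Om$ be a bounded domain (a connected open set) of $\R^n$, $n\ge5$, and consider the problem
$$
\begin{cases}
\Delta^2u=u^{\frac{n+4}{n-4}},\quad u>0&\text{in }\Om,\\
u=\Delta u=0&\text{on }\partial\Om .
\end{cases}\leqno(P)
$$
The exponent is critical, the Palais--Smale condition fails, and solvability depends on the domain. There is no solution if $\Om$ is starshaped \cite{Mi,vdV}. Ebobisse and Ould Ahmedou \cite{EO} proved that there is one if $\Om$ is smooth and $H_k(\Om,\Z_2)\ne0$ for some $k\ge1$. This is the fourth order counterpart of the theorem of Bahri and Coron \cite{BC} on $-\Delta u=u^{(n+2)/(n-2)}$. Solutions also exist in certain contractible domains \cite{GGS}. The method of \cite{BC} has since been applied to many equations, again with coefficients in $\Z_2$; see \cite{MN} for a recent example and references.

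These coefficients miss all odd torsion. For instance, the complex $S^1\cup_3e^2$ embeds in $\R^5$, and a smooth regular neighbourhood of it has $H_1(\Om,\Z)=\Z_3$ but the $\Z_2$-homology of a point. Its suspension gives a simply connected example in $\R^6$. We remove the restriction on the coefficients, and we weaken the regularity of the boundary.

\begin{thm}\label{main}
Let $\Om\subset\R^n$, $n\geq5$, be a bounded Lipschitz domain. If $H_k(\Om,\Z)\neq0$ for some $k\ge1$, then $(P)$ has a solution.
\end{thm}

This is a special case of a result on systems. Let $m\ge1$ be an integer, let $n>2m$, and let $p,q>0$ lie on the critical hyperbola
\begin{equation}\label{hyp}
\frac1{p+1}+\frac1{q+1}=\frac{n-2m}{n}.
\end{equation}
Consider
$$
\begin{cases}
(-\Delta)^mu=v^p,\quad(-\Delta)^mv=u^q,\quad u,v>0&\text{in }\Om,\\
\Delta^iu=\Delta^iv=0\quad(0\le i<m)&\text{on }\partial\Om .
\end{cases}\leqno(S)
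$$
Solutions are understood to be smooth in $\Om$, with $\Delta^iu$ and $\Delta^iv$ continuous on $\overline\Om$ for $0\le i<m$.

\begin{thm}\label{system}
Assume \eqref{hyp}, and let $\Om\subset\R^n$ be a bounded Lipschitz domain with $H_k(\Om,\Z)\neq0$ for some $k\ge1$. Then $(S)$ has a solution. If $p=q=\frac{n+2m}{n-2m}$, this solution satisfies $u=v$.
\end{thm}

Theorem \ref{main} is the case $m=2$, $p=q$. The case $m=1$, $p=q$ extends the theorem of Bahri and Coron itself. For $m=1$ and $p\ne q$, Jin and Kim \cite{JK} constructed solutions in domains with a small spherical hole when $n\geq4$ and $1<p<\frac{n-1}{n-2}$. Apart from the case $m=1$, $\min(p,q)=1$, which is $(P)$ again, we know of no earlier theorem of Bahri--Coron type for $p\neq q$, even with coefficients in $\Z_2$.

A simply connected domain with the integral homology of a point is contractible, by the theorems of Hurewicz and Whitehead. Also, $H_1(\Om,\Z)$ is the abelianization of $\pi_1(\Om)$. Hence we have the following.

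\begin{cor}
Let $\Om$ be a bounded Lipschitz domain which is not contractible, and suppose that $\pi_1(\Om)$ is trivial or is not perfect (for example, it is solvable). Then $(S)$ has a solution for all $m,p,q$ satisfying \eqref{hyp}, and so does $(P)$ if $n\geq5$.
\end{cor}

Whether non-contractibility alone suffices is an old question for the second order equation; see the survey \cite{Br}. We do not settle it. The domains left undecided are exactly those with the integral homology of a point and a nontrivial fundamental group. Our argument starts from a nonzero homology class and says nothing about them.

The proof follows the scheme of \cite{BC}. Assuming that there is no solution, we map spaces of $N$ weighted points into the sublevels of a functional. A cap product shows that these maps are homologically nontrivial for every $N$, while the interaction of the bubbles makes them trivial for large $N$. There are two main new points.

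The first is topological. Odd torsion always produces a class of odd degree modulo an odd prime. From such a class we build cycles in the spaces of weighted points, without representing it by a manifold. The role of odd degrees is familiar from the orientability of barycenter spaces of manifolds; see \cite[Corollary 10.2]{KK}.

The second is analytic. We use the dual formulation (compare \cite{HMV}) and superpose the energy densities of the bubbles instead of the bubbles themselves. A single inequality, valid for all weights and positions, then replaces the usual asymptotic expansions. Deformations are produced by the nonlinear power method \cite{Bo}. Neither the nondegeneracy of the bubbles nor a parametrization of the functions close to a sum of bubbles is needed.

Section 2 sets up the variational problem and describes its loss of compactness. Section 3 contains the energy estimate. The theorems are proved in Section 4. The lemmas on regularity, on the limit problems and on Green functions are proved in Section 5.

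\section{Notation and Preliminaries}

Throughout, $\Om$ is a bounded Lipschitz domain and \eqref{hyp} holds. We set
$$
a=\frac{p+1}p,\quad b=\frac{q+1}q,\quad \theta=\frac1a+\frac1b=1+\frac{2m}n,\quad \beta=\frac n{p+1},\quad\gamma=\frac n{q+1}.
$$
Then
$$
\beta+\gamma=n-2m,\qquad p\beta=n-\beta=\gamma+2m,\qquad q\gamma=n-\gamma=\beta+2m,\qquad pq>1 .
$$
Functions are extended by zero to $\R^n$. We write $\|\cdot\|_s$ for the norm of $L^s(\R^n)$, $\langle f,g\rangle=\int fg$, and $B_R=B(0,R)$.

Let $\Gamma(x)=c_{n,m}|x|^{2m-n}$ be the fundamental solution of $(-\Delta)^m$. For a domain $D$, let $T^1_D$ be the Dirichlet Green operator of $-\Delta$, with kernel $G^1_D$. Let $T_D=(T^1_D)^m$, with kernel $G_D$. This kernel is symmetric, vanishes outside $D\times D$, increases with $D$, and satisfies $0<G_D(x,y)\le\Gamma(x-y)$ in $D\times D$. The regular part
$$H_D(x,y)=\Gamma(x-y)-G_D(x,y)$$
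is smooth in $D\times D$, because it solves the elliptic equation $(\Delta_x^m+\Delta_y^m)H_D=0$. It is positive if $\R^n\setminus D$ has interior points. We omit the subscript when $D=\Om$.

Let $S$ be the best constant in the Hardy--Littlewood--Sobolev inequality
\begin{equation}\label{HLS}
\langle\Gamma*f,g\rangle\le S\|f\|_a\|g\|_b .
\end{equation}
Thus $T_D$ maps $L^a$ to $L^{q+1}$ and $L^b$ to $L^{p+1}$, with norm at most $S$. A \emph{weak solution in $D$} is a nonzero pair of nonnegative functions $(f,g)\in L^a\times L^b$ such that
$$
f=v^p,\quad g=u^q,\qquad\text{where } u=T_Df,\quad v=T_Dg .
$$
It satisfies $\int f^a=\langle T_Df,g\rangle=\int g^b$, and we call this number its energy. The equations and the norms are invariant under
\begin{equation}\label{scale}
f\mapsto r^{n/a}f(x_0+r\,\cdot),\qquad g\mapsto r^{n/b}g(x_0+r\,\cdot),\qquad D\mapsto(D-x_0)/r .
\end{equation}

We use three facts from the Appendix.
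\begin{itemize}
\item A weak solution in $\Om$ gives a solution of $(S)$ (Lemma \ref{bounded}).
\item There is no weak solution in a Lipschitz epigraph, that is, in a set congruent to $\{x_n>h(x')\}$ with $h:\R^{n-1}\to\R$ Lipschitz (Lemma \ref{epi}).
\item Up to \eqref{scale} there is at most one weak solution in $\R^n$, and it is radial (Lemma \ref{unique}).
\end{itemize}
By Lieb \cite{Li}, equality in \eqref{HLS} is attained by a nonzero nonnegative pair. Suitable multiples of its components form a weak solution in $\R^n$, which we denote by $(V^p,U^q)$ and centre at the origin. If $E$ is its energy, then $S=E^{1-\theta}$.

The following is a dual version of Struwe's compactness theorem \cite{St}.

\begin{pro}\label{PS}
Assume that there is no weak solution in $\Om$. Let $f_j,g_j\ge0$ be bounded sequences in $L^a(\Om)$ and $L^b(\Om)$ such that
\begin{equation}\label{approx}
\|f_j-(Tg_j)^p\|_a\to0,\qquad\|g_j-(Tf_j)^q\|_b\to0 .
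\end{equation}
Then, along a subsequence, $f_j^a\,dx$ converges weakly to $E\sum_{i=1}^N\delta_{y_i}$ for some $N\ge0$ and some points $y_i\in\overline\Om$, not necessarily distinct.
\end{pro}

\begin{proof}
We pass to subsequences freely. Let $\int f_j^a\to e$. If $e=0$ there is nothing to prove. If $e>0$, then \eqref{approx} gives $\liminf\|Tf_j\|_{q+1}>0$.

For $f\geq0$ put $[f]=\sup_{x,r}r^{-\beta}\int_{B(x,r)}f$, and let $Mf$ be the maximal function. As in \cite{He}, splitting the convolution at distance $r$ gives $\Gamma*f\le C(r^{2m}Mf+r^{-\gamma}[f])$. Optimizing in $r$ and using the maximal inequality, we get
$$\|\Gamma*f\|_{q+1}^{q+1}\le C\|f\|_a^a\,[f]^{q+1-a}.$$
So there are balls with $\int_{B(x_j,r_j)}f_j\ge cr_j^\beta$, where $c>0$. If $r_j\to0$, let $\tilde f_j,\tilde g_j,D_j$ be obtained from $f_j,g_j,\Om$ by \eqref{scale} with parameters $x_j,r_j$. By Lemma \ref{green} (i), $G_{D_j}\to G_D$ a.e., where $D$ is $\R^n$ or a Lipschitz epigraph. If $\inf r_j>0$, we do not rescale and we put $D_j=D=\Om$. In both cases $\tilde f_j\rightharpoonup f\neq0$ and $\tilde g_j\rightharpoonup g$ weakly.

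By Lemma \ref{green} (ii), $T_{D_j}\tilde f_j\to u=T_Df$ and $T_{D_j}\tilde g_j\to v=T_Dg$ a.e. Then \eqref{approx} gives $\tilde f_j\to v^p$ and $\tilde g_j\to u^q$ a.e., so $(f,g)$ is a weak solution in $D$. This forces $D=\R^n$, $r_j\to0$ and $\int f^a=E$.

Put $f_j'=(\tilde f_j-f)^+$ and $g_j'=(\tilde g_j-g)^+$. These functions vanish outside $D_j$, and they tend to $0$ weakly and a.e. By dominated convergence,
$$\tilde f_j=f+f_j'+o(1)\ \text{ in }L^a,\qquad \tilde g_j=g+g_j'+o(1)\ \text{ in }L^b .$$
By Lemma \ref{green} (ii), $T_{D_j}\tilde g_j=v+T_{D_j}g_j'+o(1)$ in $L^{p+1}$, and $T_{D_j}g'_j\to0$ a.e.

We now use the argument of Brezis and Lieb \cite{BL}. For $s>0$, $t\geq1$ and $A,B\ge0$ one has $|(A+B)^s-A^s-B^s|^t\le\e B^{st}+C_\e A^{st}$. Hence, if $w,w_j\ge0$ are bounded in $L^{st}$ and $w_j\to0$ a.e., then $(w+w_j)^s-w^s-w_j^s\to0$ in $L^t$. Moreover $w\mapsto w^s$ is uniformly continuous from bounded sets of nonnegative functions in $L^{st}$ to $L^t$. Taking $(s,t)=(p,a)$ and then $(s,t)=(a,1)$, we obtain
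$$
f_j'-(T_{D_j}g_j')^p\to0\ \text{ in }L^a,\qquad \tilde f_j^a-f^a-(f_j')^a\to0\ \text{ in }L^1 .
$$
In the same way $g_j'-(T_{D_j}f_j')^q\to0$ in $L^b$.

Scaled back to $\Om$, the pair $(f_j',g_j')$ therefore satisfies the hypotheses of the proposition, with $e-E$ in place of $e$. The measure that has been removed converges to $E\delta_y$, where $y=\lim x_j\in\overline\Om$. We conclude by repeating this step, at most $e/E$ times.
\end{proof}

We shall work with
$$
\Sigma_+=\{f\in L^a(\Om):f\ge0,\ \|f\|_a=1\},\qquad\Lambda(f)=\|Tf\|_{q+1},\qquad J(f)=\Bigl(\frac S{\Lambda(f)}\Bigr)^{\frac1{\theta-1}} .
$$
The functional $J$ is continuous on $\Sigma_+$, and $J\ge1$. Define a continuous map $\cR:\Sigma_+\to\Sigma_+$ by
$$
g_f=\Bigl(\frac{Tf}{\|Tf\|_{q+1}}\Bigr)^q,\qquad\cR f=\Bigl(\frac{Tg_f}{\|Tg_f\|_{p+1}}\Bigr)^p .
$$
Since $\|g_f\|_b=1$, H\"older's inequality gives
\begin{equation}\label{mono}
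\Lambda(f)=\langle f,Tg_f\rangle\le\|Tg_f\|_{p+1}=\langle\cR f,Tg_f\rangle\le\Lambda(\cR f).
\end{equation}

Let $\mathcal P$ be the set of probability measures on $\overline\Om$, with the distance
$$d(\nu,\nu')=\sup\Bigl\{\int\varphi\,d(\nu-\nu'):\ \varphi\text{ is $1$-Lipschitz}\Bigr\}.$$
This distance metrizes weak convergence, and its balls are convex. The map $\mu:\Sigma_+\to\mathcal P$, $\mu(f)=f^a\,dx$, is uniformly continuous. We put
$$
\cA_N=\Bigl\{\frac1N\sum_{i=1}^N\delta_{y_i}:y_i\in\overline\Om\Bigr\}\subset\mathcal P .
$$
This compact set is homeomorphic to $\overline\Om^N/\fS_N$, where $\fS_N$ is the symmetric group.

\begin{lem}\label{defor}
Assume that there is no weak solution in $\Om$.
\begin{itemize}
\item[(i)] $\cR$ is homotopic to the identity through maps which do not increase $J$.
\item[(ii)] If $J(f_j)$ and $J(\cR f_j)$ have the same finite limit $c$, then $c$ is a positive integer $N$, $\|\cR f_j-f_j\|_a\to0$, and $d(\mu(f_j),\cA_N)\to0$.
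\item[(iii)] If $[c,c']$ contains no integer, then $H_*(\{J<c'\},\{J<c\})=0$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $h_t=(1-t)f+t\cR f$. Then $0<\|h_t\|_a\le1$, and $\langle h_t,Tg_f\rangle\ge\Lambda(f)$ by \eqref{mono}. Hence $\Lambda(h_t/\|h_t\|_a)\ge\Lambda(f)$.

(ii) Write $g_j=g_{f_j}$. All the terms of \eqref{mono} tend to $L=(cE)^{1-\theta}$. Therefore
$$\|f_j+\cR f_j\|_a\ge\frac{\langle f_j+\cR f_j,Tg_j\rangle}{\|Tg_j\|_{p+1}}\longrightarrow2,$$
and $\|f_j-\cR f_j\|_a\to0$ by uniform convexity. It follows that $f_j-(Tg_j/L)^p\to0$ in $L^a$ and $g_j-(Tf_j/L)^q\to0$ in $L^b$. This says that the pair $((cE)^{1/a}f_j,(cE)^{1/b}g_j)$ satisfies \eqref{approx}. Now apply Proposition \ref{PS} to each subsequence.

(iii) By (ii) there is $\e>0$ such that $J(\cR f)\le J(f)-\e$ whenever $c\le J(f)\le c'$. So some iterate of $\cR$ maps $\{J<c'\}$ into $\{J<c\}$. By (i), this iterate is homotopic to the identity as a map of pairs.
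\end{proof}

\section{Estimate of the functional near its potential critical points at infinity}

Fix a compact set $Y\subset\Om$, and $\delta>0$ such that the closed $\delta$-neighbourhood $Y_\delta$ of $Y$ lies in $\Om$. Constants in this section may depend on $Y$ and $\delta$. We first compare the cost of truncating a bubble with the product of the integrals of its two components.

\begin{lem}\label{trunc}
For large $\lambda$ there are $f_\lambda,g_\lambda\ge0$, supported in $\overline{B_\delta}$, with $\|f_\lambda\|_a=\|g_\lambda\|_b=1$, such that the number $\e_\lambda=\int f_\lambda\int g_\lambda>0$ satisfies
$$
\langle\Gamma*f_\lambda,g_\lambda\rangle\ge S-C\e_\lambda .
$$
As $\lambda\to\infty$, we have $f_\lambda^a\,dx\rightharpoonup\delta_0$ and $\e_\lambda\to0$.
\end{lem}

\begin{proof}
Let $R=\lambda\delta$. Write $V^p=f'+f''$ and $U^q=g'+g''$, where $f',g'$ are the restrictions to $B_R$. Put
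$$
\phi=R^{-\beta}\int f',\qquad\psi=R^{-\gamma}\int g',\qquad e_1=\|f''\|_a^a,\qquad e_2=\|g''\|_b^b .
$$
We claim that for large $R$
\begin{equation}\label{tail}
e_1+e_2\le C\phi\psi .
\end{equation}
Since $\Gamma$ is superharmonic and $g'$ is radial, $\Gamma*g'(x)\le\Gamma(x)\int g'$. As $V=\Gamma*g'+\Gamma*g''$, we get
$$
e_1^{1/(p+1)}=\|V\|_{L^{p+1}(\R^n\setminus B_R)}\le C\psi+Se_2^{1/b}.
$$
Similarly $e_2^{1/(q+1)}\le C\phi+Se_1^{1/a}$. The exponents $(p+1)/b$ and $(q+1)/a$ exceed $1$, because $pq>1$. Since $e_1,e_2\to0$, it follows that $e_1+e_2\le C(\psi^{p+1}+\phi^{q+1})$ for large $R$. On $B_R$ we have $V\ge\Gamma*g'\ge cR^{-\beta}\psi$, whence $\phi\ge c\psi^p$. Likewise $\psi\ge c\phi^q$. This proves \eqref{tail}.

Now let $f_\lambda=\lambda^{n/a}f'(\lambda\,\cdot)/\|f'\|_a$ and $g_\lambda=\lambda^{n/b}g'(\lambda\,\cdot)/\|g'\|_b$. Since $\|f'\|_a\|g'\|_b\le E^\theta$, we have $\e_\lambda\ge E^{-\theta}\delta^{n-2m}\phi\psi$. Moreover
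$$
\langle\Gamma*f',g'\rangle=E-\langle f'',V\rangle-\langle U,g''\rangle+\langle\Gamma*f'',g''\rangle\ge E-e_1-e_2 .
$$
Hence $\langle\Gamma*f_\lambda,g_\lambda\rangle\ge E^{-\theta}(E-e_1-e_2)\ge S-C\e_\lambda$. Clearly $f_\lambda^a\,dx\rightharpoonup\delta_0$. By H\"older's inequality, $\int f_\lambda\to0$ and $\int g_\lambda$ is bounded.
\end{proof}

Let $\Delta_N=\{\alpha\in[0,1]^N:\sum\alpha_i=1\}$. For $y\in Y^N$ and $\alpha\in\Delta_N$ define
$$
\Phi_N(y,\alpha)=\Bigl(\sum_{i=1}^N\alpha_if_\lambda(\cdot-y_i)^a\Bigr)^{1/a}\in\Sigma_+,\qquad\Psi(\alpha)=\Bigl(\sum_{i=1}^N\alpha_i^\theta\Bigr)^{-\frac1{\theta-1}} .
$$
The map $\Phi_N$ is continuous, and it depends only on the measure $\sum\alpha_i\delta_{y_i}$. Uniformly in $N$, $y$ and $\alpha$,
\begin{equation}\label{close}
d\Bigl(\mu(\Phi_N(y,\alpha)),\sum\alpha_i\delta_{y_i}\Bigr)\le\int|x|f_\lambda^a\,dx\longrightarrow0\qquad(\lambda\to\infty).
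\end{equation}
By strict convexity, $\Psi\le N$ on $\Delta_N$, with equality only when all $\alpha_i=1/N$.

\begin{pro}\label{energy}
There are $c_0,C_1>0$ such that, for all large $\lambda$, all $N$ and all $(y,\alpha)\in Y^N\times\Delta_N$,
\begin{equation}\label{key}
\Lambda(\Phi_N(y,\alpha))\ge(S-C_1\e_\lambda)\sum_{i=1}^N\alpha_i^\theta+c_0\e_\lambda .
\end{equation}
Consequently:
\begin{itemize}
\item[(i)] $J(\Phi_N(y,\alpha))\le(1+o(1))\Psi(\alpha)$ as $\lambda\to\infty$, uniformly in $N,y,\alpha$;
\item[(ii)] if $N_0^{\theta-1}>C_1/c_0$, then $J\circ\Phi_{N_0}<N_0$ on $Y^{N_0}\times\Delta_{N_0}$ for all large $\lambda$.
\end{itemize}
\end{pro}

\begin{proof}
Choose $c_0>0$ such that $G\ge c_0$ on $Y_\delta\times Y_\delta$. Write $f_i=f_\lambda(\cdot-y_i)$, $g_i=g_\lambda(\cdot-y_i)$, and
$$f=\Bigl(\sum\alpha_if_i^a\Bigr)^{1/a},\qquad g=\Bigl(\sum\alpha_ig_i^b\Bigr)^{1/b}.$$
Since $1/a+1/b\ge1$, H\"older's inequality for sums gives
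$$f(x)g(x')\ge\sum_i\alpha_i^\theta f_i(x)g_i(x').$$
By Jensen's inequality, $f\ge\sum\alpha_if_i$ and $g\ge\sum\alpha_ig_i$, so that $\int f\int g\ge\e_\lambda$. As $\|g\|_b=1$, we obtain
\begin{align*}
\Lambda(f)\ge\langle Tf,g\rangle&=\iint\bigl(G(x,x')-c_0\bigr)f(x)g(x')\,dx\,dx'+c_0\int f\int g\\
&\ge\sum_i\alpha_i^\theta\iint\bigl(G(x,x')-c_0\bigr)f_i(x)g_i(x')\,dx\,dx'+c_0\e_\lambda .
\end{align*}
The regular part $H$ is bounded on $Y_\delta\times Y_\delta$. By Lemma \ref{trunc}, each of the last double integrals is therefore at least $S-C_1\e_\lambda$. This proves \eqref{key}, and (i) follows.

If $S>C_1\e_\lambda$, the right side of \eqref{key} is at least $SN^{1-\theta}+(c_0-C_1N^{1-\theta})\e_\lambda$. This gives (ii).
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{system}}

Assume that $H_h(\Om,\Z)\ne0$ for some $h\ge1$ and, for a contradiction, that there is no weak solution in $\Om$.

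The set $\overline\Om$ is a compact topological manifold with boundary, and $\Om$ is its interior. So the inclusion $\Om\subset\overline\Om$ is a homotopy equivalence, and the homology is finitely generated. If $H_h(\Om,\Z)$ is infinite, then $H_h(\Om,\Z_2)\ne0$. Otherwise it has $\ell$-torsion for some prime $\ell$. By the universal coefficient theorem, both $H_h(\Om,\Z_\ell)$ and $H_{h+1}(\Om,\Z_\ell)$ are then nonzero. In all cases there are a prime field $\F=\Z_\ell$ and an integer $k\ge1$ such that
\begin{equation}\label{parity}
H_k(\Om,\F)\ne0\qquad\text{and}\qquad(-1)^{k+1}=1\ \text{ in }\F .
\end{equation}
From now on the coefficients are in $\F$. Choose a finite $k$-dimensional simplicial complex $Y\subset\Om$, a simplicial $k$-cycle $z$ in $Y$, and a class $\chi\in H^k(\overline\Om)$ with $\langle\chi,z\rangle=1$. We apply Section 3 to this $Y$, and we fix $N_0\geq2$ as in Proposition \ref{energy} (ii).

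\medskip\noindent{\bf The cycles.}
Let $P_N=Y^N\times\Delta_N$, a polyhedron of dimension $d_N=N(k+1)-1$. The group $\fS_N$ permutes the points and the weights simultaneously. Put $Q_N=P_N/\fS_N$. Let $\partial Q_N$ and $\partial^2Q_N$ be the subsets where at least one, respectively at least two, of the weights vanish. For $N\ge2$ define
$$
\iota:(Q_{N-1},\partial Q_{N-1})\times Y\to(\partial Q_N,\partial^2Q_N),\qquad\iota([y,\alpha],y')=[(y,y'),(\alpha,0)] .
$$

\begin{lem}\label{cycles}
There are classes $\omega_N\in H_{d_N}(Q_N,\partial Q_N)$ such that $\omega_1=[z]$ and, for $N\geq2$,
$$
\partial\omega_N=\pm\iota_*(\omega_{N-1}\times[z])\quad\text{in }H_{d_N-1}(\partial Q_N,\partial^2Q_N).
$$
\end{lem}

\begin{proof}
We use piecewise linear chains, that is, simplicial chains up to subdivision. After two barycentric subdivisions of the product cell structure, the action on $P_N$ is simplicial, the quotient is a simplicial complex, and a permutation which preserves a simplex fixes it pointwise \cite[Chapter III]{Bre}.

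A point fixed by a nontrivial permutation satisfies $y_i=y_j$ and $\alpha_i=\alpha_j$ for some $i\ne j$. Such points form a set of dimension at most $d_N-k-1\le d_N-2$. So $\fS_N$ acts freely on the simplices of dimensions $d_N$ and $d_N-1$.

Hence an invariant chain $c$ of one of these two dimensions can be written $c=\sum_{\sigma\in\fS_N}\sigma c'$. The image of $c'$ in $Q_N$ depends only on $c$, and we denote it by $\bar c$. If $c$ has dimension $d_N$, then $\partial c=\sum_\sigma\sigma\,\partial c'$, so $\partial\bar c=\overline{\partial c}$.

Consider the chain $\zeta_N=z\times\dots\times z\times[\Delta_N]$. A transposition multiplies $z\times\dots\times z$ by $(-1)^k$ and $[\Delta_N]$ by $-1$. By \eqref{parity}, $\zeta_N$ is invariant. Its boundary lies in $Y^N\times\partial\Delta_N$. So $\overline{\zeta_N}$ is a cycle of $(Q_N,\partial Q_N)$, and we let $\omega_N$ be its class.

The part of $\partial\zeta_N$ in the face $\{\alpha_N=0\}\cong P_{N-1}\times Y$ is $\pm\zeta_{N-1}\times z$. The $N$ faces are permuted transitively, and the stabilizer of this one is $\fS_{N-1}$. Write $\zeta_{N-1}=\sum_{\sigma\in\fS_{N-1}}\sigma c'$. The invariance of $\partial\zeta_N$ then gives
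$$\partial\zeta_N=\pm\sum_{\sigma\in\fS_N}\sigma(c'\times z).$$
Thus $\partial\overline{\zeta_N}$ is the image of $\pm c'\times z$ in $Q_N$, which is $\pm\iota_*(\overline{\zeta_{N-1}}\times z)$.
\end{proof}

\noindent{\bf The cohomology classes.}
The Eilenberg--MacLane space $\mathsf K=K(\F,k)$ can be taken to be a countable CW complex and a commutative topological group, whose addition induces the addition of cohomology classes \cite{Mc}. Represent $\chi$ by a map $\kappa:\overline\Om\to\mathsf K$. The formula
$$\frac1N\sum_i\delta_{y_i}\longmapsto\sum_i\kappa(y_i)$$
defines a continuous map $\cA_N\to\mathsf K$. Its image lies in a finite subcomplex, which is an absolute neighbourhood retract. So there is $\rho>0$ such that, for every $N\le N_0$, this map extends to
$$\cU_N=\{\nu\in\mathcal P:d(\nu,\cA_N)<\rho\}.$$
Let $\tilde\chi_N\in H^k(\cU_N)$ be the class of the extension. Define $\pi_N:Q_N\to\cA_N$ by $\pi_N[y,\alpha]=\frac1N\sum\delta_{y_i}$, and put $\chi_N=\pi_N^*\tilde\chi_N\in H^k(Q_N)$. By construction,
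\begin{equation}\label{additive}
\chi_1=\chi|_Y,\qquad\iota^*\chi_N=\chi_{N-1}\times1+1\times\chi_1 .
\end{equation}

\noindent{\bf Choice of the parameters.}
By Lemma \ref{defor} (ii) and the properties of $\Psi$, we can fix $\eta\in(0,\frac12)$ such that the following hold for all $N\le N_0$.
\begin{itemize}
\item[(a)] If $J(f)<N+\eta$ and $J(\cR f)\ge N-\eta$, then $\mu(\cR f)\in\cU_N$ and $d(\mu(\cR f),\mu(f))<\rho/2$.
\item[(b)] If $[y,\alpha]\in Q_N$ and $\Psi(\alpha)\ge N-2\eta$, then $d(\sum\alpha_i\delta_{y_i},\pi_N[y,\alpha])<\rho/4$.
\end{itemize}
By \eqref{close} and Proposition \ref{energy}, we can then fix $\lambda$ so large that $J\circ\Phi_{N_0}<N_0$ and, for all $N\le N_0$,
\begin{itemize}
\item[(c)] $J(\Phi_N(y,\alpha))<\Psi(\alpha)+\eta$ and $d(\mu(\Phi_N(y,\alpha)),\sum\alpha_i\delta_{y_i})<\rho/4$.
\end{itemize}
Put $W_N=\{J<N+\eta\}$, which is empty for $N\le0$. By (c), $\Phi_N$ induces a map of triples
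$$
\Phi_N:(Q_N,\partial Q_N,\partial^2Q_N)\to(W_N,W_{N-1},W_{N-2}).
$$
We have $\Phi_N\circ\iota=\Phi_{N-1}\circ\mathrm{pr}$, where $\mathrm{pr}:Q_{N-1}\times Y\to Q_{N-1}$ is the projection.

\begin{lem}\label{cap}
Let $1\le N\le N_0$. If $\Phi_{N*}\omega_N=0$ in $H_*(W_N,W_{N-1})$, then $\Phi_{N*}(\chi_N\cap\omega_N)=0$ in $H_*(W_N,W_{N-1})$.
\end{lem}

\begin{proof}
By Lemma \ref{defor} (iii) we may replace $W_{N-1}$ by $W^-=\{J<N-\eta\}$. Let $O=W_N\cap\mu^{-1}(\cU_N)$. By (a), $\cR$ maps $(W_N,W^-)$ into $(O\cup W^-,W^-)$. Put $\Theta=\cR\circ\Phi_N$. The hypothesis gives $\Theta_*\omega_N=0$ in $H_*(O\cup W^-,W^-)$.

Consider the open sets
$$
Q'=\{\xi\in Q_N:d(\mu(\Theta\xi),\pi_N\xi)<\rho\},\qquad Q''=\Theta^{-1}(W^-)\supset\partial Q_N .
$$
They cover $Q_N$. Indeed, if $\xi=[y,\alpha]\notin Q''$, then $J(\Phi_N\xi)\ge J(\Theta\xi)\ge N-\eta$. By (c), $\Psi(\alpha)>N-2\eta$. Then (a), (b) and (c) give $\xi\in Q'$.

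We have $\Theta(Q')\subset O$. On $Q'$, the maps $\mu\circ\Theta$ and $\pi_N$ are homotopic in $\cU_N$ along segments. Hence $\Theta^*\mu^*\tilde\chi_N=\chi_N$ on $Q'$.

In the commutative diagram
$$
\begin{array}{ccc}
H_*(Q',Q'\cap Q'')&\longrightarrow&H_*(Q_N,Q'')\\[2pt]
\downarrow{\scriptstyle\Theta_*}&&\downarrow{\scriptstyle\Theta_*}\\[2pt]
H_*(O,O\cap W^-)&\longrightarrow&H_*(O\cup W^-,W^-)
\end{array}
$$
the horizontal arrows are isomorphisms, by excision. Let $\omega'\in H_*(Q',Q'\cap Q'')$ correspond to the image of $\omega_N$ in $H_*(Q_N,Q'')$. Then $\Theta_*\omega'=0$, so
$$\Theta_*(\chi_N|_{Q'}\cap\omega')=\mu^*\tilde\chi_N\cap\Theta_*\omega'=0 .$$
The class $\chi_N|_{Q'}\cap\omega'$ corresponds to the image of $\chi_N\cap\omega_N$. Therefore $\Theta_*(\chi_N\cap\omega_N)=0$ in $H_*(W_N,W^-)$. Finally, $\Theta$ and $\Phi_N$ are homotopic as maps of pairs, by Lemma \ref{defor} (i).
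\end{proof}

\begin{pro}\label{nonzero}
For $1\le N\le N_0$, we have $\Phi_{N*}\omega_N\ne0$ in $H_*(W_N,W_{N-1})$.
\end{pro}

\begin{proof}
The class $\Phi_{1*}(\chi_1\cap\omega_1)\in H_0(W_1)$ has augmentation $\langle\chi,z\rangle=1$. Lemma \ref{cap} thus gives the case $N=1$.

Let $N\ge2$. By Lemma \ref{cycles} and \eqref{additive}, in $H_*(\partial Q_N,\partial^2Q_N)$,
$$
\partial(\chi_N\cap\omega_N)=\pm\chi_N\cap\partial\omega_N=\iota_*\bigl(\pm(\chi_{N-1}\cap\omega_{N-1})\times[z]\pm\omega_{N-1}\times(\chi_1\cap[z])\bigr).
$$
Since $k\ge1$, the map $\mathrm{pr}_*$ annihilates the first term in the bracket. It sends the second to $\pm\omega_{N-1}$. As $\Phi_N\circ\iota=\Phi_{N-1}\circ\mathrm{pr}$, we find
$$
\partial\,\Phi_{N*}(\chi_N\cap\omega_N)=\pm\Phi_{N-1*}\,\omega_{N-1}\quad\text{in }H_*(W_{N-1},W_{N-2}).
$$
The right side is nonzero by induction. So $\Phi_{N*}(\chi_N\cap\omega_N)\ne0$, and Lemma \ref{cap} gives $\Phi_{N*}\omega_N\ne0$.
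\end{proof}

\noindent{\bf End of the proof.}
The compact set $\Phi_{N_0}(Q_{N_0})$ lies in $\{J<c'\}$ for some $c'\in(N_0-1+\eta,N_0)$. By Lemma \ref{defor} (iii), $H_*(\{J<c'\},W_{N_0-1})=0$. Hence $\Phi_{N_0*}\omega_{N_0}=0$, contrary to Proposition \ref{nonzero}. There is thus a weak solution $(f,g)$ in $\Om$, and by Lemma \ref{bounded} it gives a solution $(u,v)$ of $(S)$.

If $p=q$, the positivity of $T$ on $L^2(\Om)$ gives
$$
0\le\langle T(f-g),f-g\rangle=\int(u-v)(v^p-u^p),
$$
so $u=v$. This proves Theorem \ref{system}, and with it Theorem \ref{main}. \qed

\section{Appendix}

The first lemma gives both the boundedness of weak solutions and their decay at infinity. For $s,t>0$, let $K_{s,t}(i)=2^{-si}$ for $i\ge0$ and $K_{s,t}(i)=2^{ti}$ for $i<0$.

\begin{lem}\label{seq}
Let $(\sU_i)_{i\in\Z}$ and $(\sV_i)_{i\in\Z}$ be bounded nonnegative sequences which tend to $0$ as $i\to+\infty$. Suppose that
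$$
\sU_i\le C\sum_jK_{s,t}(i-j)\sV_j^p,\qquad\sV_i\le C\sum_jK_{t,s}(i-j)\sU_j^q .
$$
If $0<\sigma<\min(s,p\tau)$ and $0<\tau<\min(t,q\sigma)$, then $\sU_i=O(2^{-\sigma i})$ and $\sV_i=O(2^{-\tau i})$ as $i\to+\infty$.
\end{lem}

\begin{proof}
For $L>0$ put $w_i=2^{\min(i^+,L)}$, so that $w_i\le2^{(i-j)^+}w_j$. The numbers $A=\sup\sU_i^{1/\sigma}w_i$ and $B=\sup\sV_i^{1/\tau}w_i$ are finite. Since $\sigma<s$, the first inequality gives $A\le C'\sup_j\sV_j^{p/\sigma}w_j$. Since $p/\sigma>1/\tau$, we have $C'\sV_j^{p/\sigma}\le\frac12\sV_j^{1/\tau}$ for large $j$. Thus $A\le C''+B/2$. Likewise $B\le C''+A/2$. The constants do not depend on $L$, and we let $L\to\infty$.
\end{proof}

\begin{lem}\label{bounded}
Every weak solution, in any domain $D$, is bounded. If $D=\Om$, the pair $(u,v)$ solves $(S)$.
\end{lem}

\begin{proof}
Put $\sU_i=\sup_x\|u\|_{L^{q+1}(B(x,2^{-i}))}$ and $\sV_i=\sup_x\|v\|_{L^{p+1}(B(x,2^{-i}))}$. These sequences are bounded, and they tend to $0$ as $i\to+\infty$.

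In the inequality $u\le\Gamma*v^p$, split $v^p$ into its parts on $B(x,2^{1-i})$ and on the dyadic annuli around this ball. Using \eqref{HLS} for the first part and H\"older's inequality for the others, we get
$$
\sU_i\le C\sum_{l\ge1}2^{-\gamma l}\,\sV_{i-l}^p,\qquad\text{and likewise}\qquad\sV_i\le C\sum_{l\ge1}2^{-\beta l}\,\sU_{i-l}^q .
$$
Since $q\gamma>\beta$ and $p\beta>\gamma$, we can choose $\sigma\in(\beta/q,\gamma)$ and $\tau\in(\gamma/p,\beta)$. Lemma \ref{seq} applies with $(s,t)=(\gamma,\beta)$. A dyadic decomposition around $x$ now gives
$$
u(x)\le C\sum_{i\in\Z}2^{\gamma i}\sV_i^p<\infty,\qquad v(x)\le C\sum_{i\in\Z}2^{\beta i}\sU_i^q<\infty .
$$

Let $D=\Om$ and $0\le i<m$. The functions $(-\Delta)^iu=(T^1_\Om)^{m-i}f$ and $(-\Delta)^iv=(T^1_\Om)^{m-i}g$ solve Dirichlet problems with bounded right sides in a Lipschitz domain. So they are continuous on $\overline\Om$ and vanish on $\partial\Om$. Since $u,v>0$ in $\Om$, interior Schauder estimates show that they are smooth there.
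\end{proof}

The next proof is an integral form of the translation argument of Esteban and Lions \cite{EL}.

\begin{lem}\label{epi}
There is no weak solution in a Lipschitz epigraph $D=\{x_n>h(x')\}$.
\end{lem}

\begin{proof}
Let $(f,g)$ be one. By symmetry we may assume $q\ge p$, so that $q>1$.

We first show that $g\in W^{1,b}(\R^n)$. Let $w=(T_D^1)^{m-1}f$. Since $f\in L^a\cap L^\infty$, the mapping properties of Riesz potentials give $w\in L^{q+1}\cap L^\infty$. Exhaust $D$ by smooth bounded domains $D_i$ and put $u_i=T^1_{D_i}w$, so that $u_i\uparrow u$. Testing $-\Delta u_i=w$ with $u_i^q$ gives
$$q\int u_i^{q-1}|\nabla u_i|^2\le\|w\|_{q+1}\|u\|_{q+1}^q .$$
By H\"older's inequality, $\|\nabla u_i^q\|_b\le q\|u_i^{(q-1)/2}\nabla u_i\|_2\|u_i\|_{q+1}^{(q-1)/2}$, and this is bounded. Hence $g=\lim u_i^q\in W^{1,b}(\R^n)$.

For $t\ge0$ put $f_t=f(\cdot-te_n)$, $g_t=g(\cdot-te_n)$, and
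$$
F(t)=\langle T_Df_t,g_t\rangle=\iint G_D(x+te_n,y+te_n)f(x)g(y)\,dx\,dy .
$$
H\"older's inequality gives $\langle v,f_t\rangle\le\|v\|_{p+1}\|f\|_a=\langle v,f\rangle$, and similarly $\langle u,g_t\rangle\le\langle u,g\rangle$. Therefore, as $t\to0$,
$$
F(t)-F(0)\le\langle T_D(f_t-f),g_t-g\rangle\le S\|f_t-f\|_a\|g_t-g\|_b=o(t).
$$
On the other hand, $G_D(x+te_n,y+te_n)=G_{D-te_n}(x,y)$ is nondecreasing in $t$. Since $f,g>0$ in $D$, Fatou's lemma shows that its derivative at $t=0$ vanishes a.e. in $D\times D$. That is, $(\partial_{x_n}+\partial_{y_n})H_D\equiv0$. Hence $H_D(x,y)=H_{D-te_n}(x,y)$ for all $t>0$. As $t\to\infty$, the domains $D-te_n$ increase to $\R^n$, so the right side tends to $0$. This contradicts $H_D>0$.
\end{proof}

Hang \cite[Theorem 1.1]{Ha} proved, for all exponents satisfying \eqref{hyp}, that for any weak solution in $\R^n$ the functions $u,v$ are smooth, radial about a common point, and strictly decreasing. Uniqueness is known for $p=q$ \cite{CLO} and for ground states with $m=1$ \cite{HV}. It was recently obtained for all real orders $\geq2$ by Lu \cite{Lu}, who also studies the sign changes of the difference of two solutions. To keep the paper self-contained we give a short proof for integer $m$.

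\begin{lem}\label{unique}
Any two weak solutions in $\R^n$ differ by a transformation \eqref{scale}.
\end{lem}

\begin{proof}
By Hang's theorem we may assume that they are radial about $0$ and decreasing. We may also assume $q\ge p$, so that $q>1$ and $\gamma\le\beta$.

Let $(u,v)$ be one of them. Put $\sU_i=2^{\gamma i}u(2^i)$ and $\sV_i=2^{\beta i}v(2^i)$. By monotonicity and integrability, these sequences are bounded and tend to $0$ as $i\to+\infty$. Since $\Gamma$ is superharmonic and $v$ is radial,
$$u(x)\le C\int\max(|x|,|y|)^{2m-n}v(y)^p\,dy,$$
and there is a similar bound for $v$. This gives the hypotheses of Lemma \ref{seq} with $(s,t)=(\beta,\gamma)$. Choose $\sigma\in(\gamma/q,\min(\beta,p\gamma))$ and $\tau\in(\sigma/p,\gamma)$. We obtain $u^q=O(|x|^{-n-(q\sigma-\gamma)})$ at infinity, where $q\sigma>\gamma$. It follows that
$$
|x|^{n-2m}v(x)\longrightarrow A=c_{n,m}\int u^q\in(0,\infty)\qquad(|x|\to\infty).
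$$

For $0\le i<m$ put $w_i=(-\Delta)^iu$ and $w_{m+i}=(-\Delta)^iv$. These are Riesz potentials of $f\in L^a\cap L^\infty$ or of $g\in L^b\cap L^\infty$. So they are positive, radial, and tend to $0$ at infinity. They are real analytic, being smooth solutions of an analytic elliptic system \cite{Mo}. A dilation by $r$ multiplies $A$ by $r^{-\gamma}$, and it multiplies each $w_i(0)$ by a positive power of $r$.

Denote the corresponding objects for the second solution by $\tilde A$ and $\tilde w_i$, and let $z_i=w_i-\tilde w_i$. Then
\begin{equation}\label{cyclic}
-\Delta z_i=c_iz_{i+1}\qquad(i\in\Z/2m\Z)
\end{equation}
with continuous positive coefficients $c_i$. Dilate the second solution so that $\tilde A=A$. If all the $z_i(0)$ vanish, Gronwall's lemma applied to the integrated form of \eqref{cyclic} gives $z_i\equiv0$, and we are done.

Suppose instead that $z_{i_0}(0)\ne0$ for some $i_0$. Dilate the second solution again, so that $z_{i_0}(0)=0$. Now $\tilde A\neq A$, so $z_m=v-\tilde v$ has no zeros for large $|x|$. By analyticity it has finitely many zeros as a function of $r=|x|$. By \eqref{cyclic}, none of the $z_i$ vanishes identically.

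Let $Z_i$ be the number of sign changes of $z_i$ on $(0,\infty)$. Suppose that $z_i$ takes nonzero values of alternating signs at $l$ points. Since $z_i(\infty)=0$, the mean value theorem shows that $z_i'$ does so at $l$ points, and at $l+1$ points if $z_i(0)=0$. Since $r^{n-1}z_i'$ vanishes at $0$, its derivative $-r^{n-1}c_iz_{i+1}$ alternates at least as many times. Hence $Z_i\le Z_{i+1}$ for all $i$, and $Z_{i_0}+1\le Z_{i_0+1}$. Going once around the cycle gives $Z_m+1\le Z_m$. This is impossible, because $Z_m$ is finite.
\end{proof}

\begin{lem}\label{green}
{\rm(i)} Suppose that $r_j\to0$ and that $B(x_j,r_j)$ meets $\Om$. Put $D_j=(\Om-x_j)/r_j$. Along a subsequence, $G_{D_j}\to G_D$ a.e. in $\R^n\times\R^n$, where $D$ is $\R^n$ or a Lipschitz epigraph.

{\rm(ii)} Let $D_j,D$ be any domains with $G_{D_j}\to G_D$ a.e., and let $f_j\rightharpoonup f$ weakly in $L^a$. Then $T_{D_j}f\to T_Df$ in $L^{q+1}$ and $T_{D_j}f_j\to T_Df$ in $L^1_{\rm loc}$. The same holds with $(b,p)$ in place of $(a,q)$.
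\end{lem}

\begin{proof}
(i) By dominated convergence it suffices to treat the kernels $G^1$. If $\operatorname{dist}(x_j,\partial\Om)/r_j\to\infty$ along a subsequence, take $D=\R^n$. Otherwise, after a rotation and along a subsequence, $D_j$ coincides in any fixed ball, for large $j$, with $\{x_n>h_j(x')\}$. Here the $h_j$ are uniformly Lipschitz and converge locally uniformly to some $h$, and we take $D=\{x_n>h(x')\}$.

In both cases, every compact subset of $D$ lies in $D_j$ for large $j$. So $\liminf G^1_{D_j}\ge G^1_D$, which settles the first case.

In the second case, a point outside $\overline D$ is outside $D_j$ for large $j$. Also, given $\e,R>0$, we have $D_j\cap B_R\subset D-\e e_n$ for large $j$. By the maximum principle, for $x,y\in D_j\cap B_R$,
$$
G^1_{D_j}(x,y)\le G^1_{D_j\cap B_R}(x,y)+C(R-|y|)^{2-n}\le G^1_D(x+\e e_n,y+\e e_n)+C(R-|y|)^{2-n}.
$$
Let $j\to\infty$, then $\e\to0$ and $R\to\infty$. Since $\partial D$ has measure zero, (i) follows.

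(ii) The first assertion follows from dominated convergence and \eqref{HLS}. For a ball $B$,
$$
\|(T_{D_j}-T_D)f_j\|_{L^1(B)}\le\|f_j\|_a\,\Bigl\|\int_B|G_{D_j}-G_D|(x,\cdot)\,dx\Bigr\|_{p+1}.
$$
This tends to $0$ by dominated convergence, since $\Gamma*\mathbf 1_B\in L^{p+1}$. By the same estimate, replacing $G_D(x,y)$ by $\min(G_D(x,y),L)\mathbf 1_{B_L}(y)$ changes $T_D(f_j-f)$ by an amount which is small in $L^1(B)$ for large $L$, uniformly in $j$. For this truncated kernel, the images of $f_j-f$ are uniformly bounded and tend to $0$ pointwise.
\end{proof}

\end{document}
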